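# Zero-temperature Potts dynamics on the triangular lattice: curvature flow of networks, Herring's condition and the von Neumann–Mullins law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the diffusive scaling limit of the zero-temperature Glauber dynamics of the Potts model on the triangular lattice. We prove that the interfaces converge to a network moving by anisotropic curvature, whose triple junctions move freely and keep angles of $120^\circ$. This holds as long as the limit flow is regular and no junction is aligned with a lattice bond. We then derive the von Neumann–Mullins law, with an explicit constant. We also construct a homothetically shrinking grain to which the results apply.

## 1. Introduction

Grain growth in a planar polycrystal has two classical descriptions. In the continuum one, the grain boundaries form a network whose arcs move by curvature and meet at triple junctions according to Herring's force balance [11, 20]. In the lattice one, every site carries one of $q$ colours, and the colours follow a Monte Carlo dynamics for the Potts energy [1]. The lattice model is widely used to simulate the continuum one. The usual test of their agreement is the von Neumann–Mullins law [20, 21]: the area of a grain with $n$ sides changes at a rate proportional to $n-6$.

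The continuum flow has been studied extensively, see [3, 8, 19]. It has been obtained as a limit of deterministic models, such as thresholding schemes and Allen–Cahn systems [9, 16, 17]. Deriving motion by curvature from a short-range stochastic spin dynamics is a problem formulated by Spohn [22]. For the zero-temperature Ising model on $\mathbb Z^2$ it was solved by Lacoin, Simenhaus and Toninelli [14, 15]; see also [4, 6, 12].

With three or more colours two difficulties appear. First, the dynamics is not monotone, and monotonicity is the main tool of [14, 15]. Second, the angle condition has to emerge from the fluctuations of a junction, since the energy does not select it. On the triangular lattice the macroscopic energy is a hexagonal crystalline length, which has many minimal triods with unequal angles [2]. Simulations also show that the lattice matters. The zero-temperature dynamics freezes on the square and honeycomb lattices but coarsens on the triangular one [5, 7], and deviations from the von Neumann–Mullins law have been observed [18]. To our knowledge, neither this law nor Herring's condition has been derived rigorously from a Potts dynamics.

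In this paper we derive both on the triangular lattice. We draw the sites as hexagonal cells of side $\varepsilon$. At rate $\varepsilon^{-2}$, each cell adopts one of the most frequent colours among its six neighbours. The limit is the flow of networks with $120^\circ$ junctions and normal velocity
$$
V=a(\theta)\kappa,\qquad a(\theta)=\frac{9}{8\cos^2\theta}\quad\text{for }|\theta|\le\frac\pi6,\qquad a\Big(\theta+\frac\pi3\Big)=a(\theta). \tag{1.1}
$$
Here $\kappa$ is the curvature and $\theta$ is the tangent angle, measured from a side of a cell. The angles $\frac\pi6+\frac\pi3\mathbb Z$, which are those of the lattice bonds, are called *singular*.

The main result is the following (see Theorem 3.1).

**Theorem 1.1.** *Let $\{\Gamma(t)\}_{t\in[0,T]}$ be a regular solution of (1.1) whose tangents at the junctions are never singular. Initially give each cell the colour of the grain of $\Gamma(0)$ containing its centre. Then, for small $\varepsilon$, the following holds with probability at least $1-\varepsilon^{1/120}$. For all $t\in[0,T]$ the lattice interface has the topology of $\Gamma(t)$, and each of its arcs is within Hausdorff distance $\varepsilon^{1/120}$ of the corresponding arc of $\Gamma(t)$.*

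The numbers of colours and of junctions are arbitrary. No convexity or symmetry is assumed, and away from the junctions the arcs may have singular tangents of any kind. The exponent is not optimized.

Our second result concerns single grains (see Section 4.1).

**Theorem 1.2.** *In the setting of Theorem 1.1, consider a grain which is a disc bounded by $n$ arcs, and let $\mathcal N(t)$ be the number of cells of the corresponding lattice grain. Then, on the same event,*
$$
\sup_{t\le T}\Big|\varepsilon^2\big(\mathcal N(t)-\mathcal N(0)\big)-\frac{n-6}{2}\,t\Big|\le C\varepsilon^{1/120}.
$$

Thus a grain gains $(n-6)/2$ cells in the time in which each cell is updated once on average.

As in [14, 22], a monotone piece of interface behaves as an exclusion process. At a junction, three such processes exchange particle–hole pairs. The entropy method [10, 13] shows that their densities equalize, and this is Herring's condition (Lemma 3.5). We compare the lattice and continuum evolutions through a weighted volume error, of the kind used in [8]. In contrast to [8], we need no relative energy. The reason is that the tangent angle modulo $\pi/3$ is a single continuous function on the network, from which we build a stream function for the motion. The description of a $120^\circ$ junction by one scalar, with normal displacements summing to zero, is used for the crystalline hexagonal flow in [2].

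We take the regular solution as given, and do not treat topological changes or positive temperatures. Nor do we treat a junction rotating through a singular direction, where a cell can touch two arcs and microscopic grains can detach. Section 5 gives a class of networks for which such a rotation never occurs.

## 2. Preliminaries

### 2.1. Notation

We write $e(\theta)=(\cos\theta,\sin\theta)$ and $e_k=e(k\pi/3)$, and denote by $\perp$ the counterclockwise rotation by $90^\circ$. Set $A=3\sqrt3/2$. For $\theta$ in the sector $S_k:=[\frac{k\pi}3-\frac\pi6,\frac{k\pi}3+\frac\pi6]$ define
$$
\Theta(\theta):=\frac{Ak}2+\frac98\tan\Big(\theta-\frac{k\pi}3\Big).
$$
Then $\Theta'=a$ and $\Theta(\theta+\frac\pi3)=\Theta(\theta)+\frac A2$, so that (1.1) reads $V=\partial_s\Theta(\theta)$.

### 2.2. The dynamics

Let $\mathbb T:=\mathbb R^2/\sqrt3(\mathbb Ze_0^\perp+\mathbb Ze_1^\perp)$ and $1/\varepsilon\in\mathbb N$. We tile $\mathbb T$ by regular hexagons, called *cells*, with sides of length $\varepsilon$ parallel to the $e_k$. Each cell has area $A\varepsilon^2$, and the centres form a triangular lattice.

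A *configuration* $\sigma$ assigns to each cell a colour in $\{1,\dots,q\}$, and we view it as a function on $\mathbb T$. Its *interface* is the set of edges separating different colours. The number of these edges is the Potts energy $H(\sigma)$.

Each cell is updated at rate $\varepsilon^{-2}$ and chooses uniformly among the most frequent colours of its six neighbours. This is the zero-temperature heat bath dynamics. We denote the process by $\sigma_t$ and its generator by $\mathcal L$, and quote rates without the factor $\varepsilon^{-2}$. A change of colour is a *flip*. Flips never increase $H$, and a flip which preserves $H$ is reversed at the same rate.

### 2.3. Networks and their curvature flow

**Definition 2.1 (Network).** A *network* $\Gamma\subset\mathbb T$ is a finite union of oriented embedded $C^2$ arcs $\Gamma_i$, meeting only at endpoints. Each endpoint, called a *junction*, belongs to exactly three arcs, which form angles of $120^\circ$. The components of $\mathbb T\setminus\Gamma$, called *grains*, are coloured so that the colours $R_i$ and $L_i$ on the right and on the left of $\Gamma_i$ differ.

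We write $\theta_i$ for a continuous determination of the tangent angle of $\Gamma_i$, and set $\nu=e(\theta_i)^\perp$ and $\kappa=\partial_s\theta_i$.

**Definition 2.2 (Regular flow).** A family of networks $\{\Gamma(t)\}_{t\in[0,T]}$ with fixed incidences and colours is a *regular flow* if its arcs have regular parametrizations $p_i\in C^2([0,1]\times[0,T];\mathbb T)$ with $V:=\partial_tp_i\cdot\nu=a(\theta_i)\kappa$. We denote by $u_t$ the colouring of $\mathbb T\setminus\Gamma(t)$.

Until Section 5 we fix a regular flow such that

**(N)** for no $t\in[0,T]$ is the tangent angle of an arc at a junction singular.

We choose $r_0>0$ small, depending only on the flow, and then $\delta>0$ much smaller than $r_0$. Constants implicit in $O(\delta)$ depend only on the flow. The other constants may depend also on $\delta$ and $q$, but not on $\varepsilon$ or $t$, and $\varepsilon$ is always small.

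Near a junction we use the following convention. The three arcs are oriented away from it and numbered counterclockwise by $i\in\{0,1,2\}$, modulo $3$, so that $L_i=R_{i+1}$. The picture is rotated by a multiple of $\pi/3$ so that $\theta_i$ lies in the interior of $S_{2i}$. This is possible by (N).

### 2.4. Adapted configurations

**Definition 2.3 (Adapted configuration).** For $0<\eta\le2\delta$, let $\mathcal A_t(\eta)$ be the set of configurations $\sigma$ such that:

- (a) $\sigma=u_t$ at distance greater than $\eta$ from $\Gamma(t)$;
- (b) every interface edge can be oriented so that, for some $i$, it has colour $R_i$ on its right and $L_i$ on its left, and makes an angle at most $\frac\pi2+\eta$ with the tangent at some $y\in\Gamma_i(t)$ within distance $\eta$ of its midpoint.

Distinct arcs with the same two colours are disjoint, so the edge determines $i$. We say that it *belongs to* the arc $i$. Its *direction* is the integer $\varphi$ such that it points along $e_\varphi$ and $|\frac{\varphi\pi}3-\theta_i(y)|\le\frac\pi2+\eta$. Since $r_0$ and $\delta$ are small and (N) holds, we have:

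- **(D1)** in any ball of radius $r_0$, the directions of the edges belonging to one arc lie in a set of four consecutive integers;
- **(D2)** in the ball of radius $r_0$ around a junction, the edges belonging to the arc $i$ have directions in $\{2i-1,2i,2i+1\}$, and make angles less than $\pi/2$ with the nearby tangents of $\Gamma_i$.

**Remark 2.4.** The initial configuration of Theorem 1.1 lies in $\mathcal A_0(C\varepsilon)$. Indeed, let $x,x'$ be adjacent centres with different colours. They are within $C\varepsilon$ of an arc with these two colours, say $x$ on its right and $x'$ on its left. Hence $(x'-x)\cdot\nu\ge-C\varepsilon^2$, which gives (b).

**Lemma 2.5 (Structure of the interface).** *The interface of $\sigma\in\mathcal A_t(2\delta)$ is a union of simple lattice paths $\gamma_i$, with the same incidences as the arcs $\Gamma_i(t)$ and with at most $C/\varepsilon$ edges. Near each junction, three paths start from a single vertex with directions $2i+\iota$, for one $\iota\in\{-1,0,1\}$.*

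We call $\iota$ the *type* of the junction in $\sigma$.

*Proof.* At a vertex with two colours there is one incoming and one outgoing interface edge, both belonging to the same arc. A vertex with three colours lies within $O(\delta)$ of a junction. If the colours appear around it in the same cyclic order as at the junction, its three edges are outgoing, with directions $\varphi,\varphi+2,\varphi+4$. Otherwise they are incoming, with directions $\varphi,\varphi-2,\varphi-4$ modulo $6$, and (D2) excludes this for each $\varphi\in\{-1,0,1\}$.

The directions of two consecutive edges differ by one. Hence
$$
\text{the sum of two consecutive edges makes an angle at most }\tfrac\pi3+O(\delta)\text{ with the tangent.} \tag{2.1}
$$
So the edges belonging to $i$ form disjoint paths which advance along $\Gamma_i$ by at least $c\varepsilon$ every two steps. Each of them runs from a three-colour vertex near the initial junction of $\Gamma_i$ to one near the final junction.

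Take an interior point of $\Gamma_i$, with $\theta_i\in S_k$, and a row of cells in the direction $e_k^\perp$ which crosses $\Gamma_i$ there. By (b), all interface edges crossing the row have direction $k$. Along the row the colour can therefore change only from $R_i$ to $L_i$, and it does so exactly once. Thus there is one path for each arc, and consequently one three-colour vertex near each junction. $\square$

**Lemma 2.6 (Four directions).** *Let $\sigma\in\mathcal A_t(2\delta)$, and orient the boundary of $\{\sigma=\mu\}$ with the colour $\mu$ on its left. In any ball of radius $r_0/10$, this boundary uses at most four consecutive directions. Moreover, the interface edges of any cell are at most four and are consecutive.*

*Proof.* Away from the junctions the first assertion is (D1). Near a junction, by (D2), the boundary of the colour $L_0=R_1$ has directions $-1,0,1$ along $\gamma_0$ and $-2,-1,0$ along the reversed $\gamma_1$.

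For the second assertion, let the cell have colour $\mu$, and rotate so that the allowed directions are $0,1,2,3$. Label the sides of the cell by their counterclockwise directions. Sides $4$ and $5$ are not in the interface. If side $0$ is in the interface, so is side $1$, since otherwise the boundary would continue with direction $-1$. Similarly, if side $3$ is in the interface, so is side $2$. The assertion follows. $\square$

### 2.5. Flips of an adapted configuration

A *string* of length $n$ is a subpath with directions
$$
k,\ k+s_1,\ k,\ k+s_2,\ \dots,\ k+s_n,\ k,\qquad s_j=\pm1 .
$$
The $s_j$ are its *letters*. By (D2), at a junction of type $0$ the path $\gamma_i$ begins with a string of length at least $c/\varepsilon$, with $k=2i$. We denote its letters by $s^i_1,s^i_2,\dots$, and set
$$
I_i:=\mathbf 1\{s^i_1=+1,\ s_1^{i+1}=-1\}.
$$

**Lemma 2.7 (Flips).** *The flips of $\sigma\in\mathcal A_t(2\delta)$ are the following.*

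- *(a) Swaps. Two adjacent distinct letters of a string are exchanged, at rate $1/2$.*
- *(b) Four consecutive edges of a path which are sides of one cell are replaced by its other two sides, at rate $1$.*
- *(c) Junction moves. At a junction of type $0$ with $I_i=1$, the cell between $\gamma_i$ and $\gamma_{i+1}$ takes each of the other two colours at rate $1/3$. These moves connect the three configurations whose sequences of letters are*
$$
(+\omega_0,\,-\omega_1,\,\omega_2),\qquad(\omega_0,\,+\omega_1,\,-\omega_2),\qquad(-\omega_0,\,\omega_1,\,+\omega_2), \tag{2.2}
$$
*where $\pm\omega$ is the sequence $\omega$ preceded by the letter $\pm1$.*
- *(d) At a junction of type $\pm1$, if the first three edges of a path are sides of one cell, this cell flips at rate $1$.*

*Flips (a) and (c) preserve $H$, while (b) and (d) decrease it. In (a) and (b), each new edge is an old one translated perpendicularly to itself across the cell. A flip maps $\mathcal A_t(\eta)$ into $\mathcal A_t(\eta+C\varepsilon)$.*

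*Proof.* Consider a cell with no three-colour vertex. By Lemma 2.6 its interface edges are $n\le4$ consecutive edges of one path. It does not flip if $n\le2$. The case $n=3$ is (a), and $n=4$ is (b).

Now consider the cell between $\gamma_0$ and $\gamma_1$ at a junction. By Lemma 2.6 its interface edges are initial portions of these two paths. Put the three-colour vertex at the origin and take $\varepsilon$ as the unit of length.

If $\iota=0$, each portion has one or two edges, and the cell can flip only if both have two, that is, if $I_0=1$. The three colours are then tied. The paths $\gamma_0,\gamma_1,\gamma_2$ leave the cell at $e_0+e_1$, $e_1+e_2$ and $0$. After a flip to $R_0$ the three-colour vertex is $e_1+e_2$. From there $\gamma_0$ reaches $e_0+e_1$ with directions $0,-1$, and $\gamma_2$ reaches $0$ with directions $4,5$. This gives the third configuration in (2.2). The flip to $L_1$ is the mirror image and gives the second.

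If $\iota=1$, the portion of $\gamma_0$ has one edge. The portion of $\gamma_1$ has two edges, or three if it starts with directions $3,2,1$. Only in the last case does the cell flip. It takes the colour $L_1$, and $H$ decreases by one. The new edges have directions $2,3$ on $\gamma_1$ and $4$ on $\gamma_2$. The case $\iota=-1$ is symmetric.

In (c) and (d) the new edges have the directions listed in (D2). Together with the description of (a) and (b), this proves the last assertion. $\square$

## 3. Scaling limit of the Potts dynamics

By Remark 2.4, the next result contains Theorem 1.1.

**Theorem 3.1 (Convergence to the curvature flow).** *Let $\{\Gamma(t)\}_{t\in[0,T]}$ be a regular flow satisfying (N), and let $\sigma_0\in\mathcal A_0(\varepsilon^{1/20})$. For small $\varepsilon$, with probability at least $1-\varepsilon^{1/120}$, the following hold for all $t\in[0,T]$:*

- *$\sigma_t\in\mathcal A_t(2\delta)$;*
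- *each path $\gamma_i$ of $\sigma_t$ is within Hausdorff distance $\varepsilon^{1/120}$ of $\Gamma_i(t)$;*
- *$\sigma_t=u_t$ outside the $\varepsilon^{1/120}$-neighbourhood of $\Gamma(t)$.*

The proof is given in Section 4. It rests on the probabilistic estimates of Section 3.1 and on the deterministic inequality of Section 3.3.

### 3.1. Local equilibrium

Choose times $0=t_0<\dots<t_M=T$, independent of $\varepsilon$, such that $\mathcal A_t(\eta)\subset\mathcal A_{t'}(\eta+\delta/4)$ whenever $\eta\le3\delta/2$ and $t,t'$ lie in the same interval $[t_m,t_{m+1}]$. Set $\Omega_t:=\mathcal A_{t_m}(\delta)$ for $t\in[t_m,t_{m+1})$, and $\Omega_T:=\mathcal A_T(\delta)$. Let $\tau$ be the first time at which $\sigma_t\notin\Omega_t$. By Lemma 2.7,
$$
\sigma_t\in\mathcal A_t(2\delta)\ \text{ for }t\le\tau\wedge T,\qquad\sigma_\tau\notin\mathcal A_\tau(\delta/2)\ \text{ if }\tau\le T. \tag{3.1}
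$$
Put
$$
f_t(\sigma):=\mathbb P(\sigma_t=\sigma,\ \tau>t),\qquad\langle F\rangle_t:=\sum_\sigma f_t(\sigma)F(\sigma).
$$

We identify a configuration with its tuple of paths. Swaps and junction moves make sense for arbitrary tuples of lattice paths, and we extend $f_t$ by zero to all such tuples. Define
$$
D_t:=\sum_{\sigma\sim\sigma'}\Big(\sqrt{f_t(\sigma)}-\sqrt{f_t(\sigma')}\Big)^2+\big\langle\#\{\text{flips which decrease }H\}\big\rangle_t,
$$
where the sum is over ordered pairs related by a swap or a junction move. We often omit the subscript $t$.

**Lemma 3.2 (Entropy estimate).** *$\int_0^TD_t\,dt\le C\varepsilon|\log\varepsilon|$.*

*Proof.* We work on one interval $[t_m,t_{m+1})$, where $\Omega_t=\Omega$ is fixed. Let $\pi_t(\sigma):=\mathbb P(\sigma_{t\wedge\tau}=\sigma,\ \tau>t_m)$, so that $\pi_t=f_t$ on $\Omega$. By Lemma 2.5, $\pi_t$ is supported on at most $e^{C/\varepsilon}$ configurations. Hence $S(t):=\sum\pi_t\log\pi_t$ lies in $[-C/\varepsilon,0]$.

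Call a flip from $\Omega$ *one-way* if it decreases $H$ or leaves $\Omega$. Let $c(\sigma,\sigma')\in[\frac13,1]$ be the rate of a flip, and let $Q_t$ be the sum of $c(\sigma,\sigma')f_t(\sigma)$ over the one-way flips. Since $H\le C/\varepsilon$ on $\Omega$, the stopped process makes at most $C/\varepsilon$ one-way flips. Therefore $\int Q_t\,dt\le C\varepsilon$.

The forward equation gives
$$
\varepsilon^2S'(t)=\sum_{\sigma\in\Omega}\sum_{\sigma'}c(\sigma,\sigma')\,\pi_t(\sigma)\log\frac{\pi_t(\sigma')}{\pi_t(\sigma)} .
$$
For the flips which are not one-way the rates are symmetric, and we use $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$. For the one-way flips we use $\log x\le4|\log\varepsilon|+\varepsilon^4x$ and the fact that each $\sigma'$ has at most $C\varepsilon^{-2}$ predecessors. This yields
$$
\varepsilon^2S'\le-cD^\circ+4|\log\varepsilon|\,Q+C\varepsilon^2,
$$
where $D^\circ$ is the part of the first sum in $D$ with $\sigma,\sigma'\in\Omega$. By Lemma 2.7, $D\le D^\circ+CQ$. Integration in time concludes the proof. $\square$

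From now on $\ell:=\lfloor\varepsilon^{-1/6}\rfloor$.

**Lemma 3.3 (Exchangeability).** *Prescribe the positions of at most three disjoint strings of length $\ell$, each by a path and by the index of its first edge counted from one end. Let $F$ be a bounded function vanishing unless there are strings at these positions. Let $\widetilde F$ be its average over the permutations of the letters within each string. Then*
$$
|\langle F\rangle-\langle\widetilde F\rangle|\le C\|F\|_\infty\,\ell^2\sqrt D .
$$

*Proof.* Consider the set of tuples having strings at the given positions. An adjacent transposition of letters is an involution of this set, and composing $\sqrt f$ with it changes $\sqrt f$ by at most $\sqrt D$ in the Euclidean norm. A permutation $\Pi$ is a product of at most $3\ell^2$ such transpositions. Hence, by Cauchy–Schwarz,
$$
\|f\circ\Pi-f\|_1\le2\|\sqrt f\circ\Pi-\sqrt f\|_2\le6\ell^2\sqrt D .
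$$
Now average over $\Pi$. $\square$

The next lemma shows that edges with opposite directions are rarely close along a path. Let $Y_n(\sigma)$ be the number of subpaths with directions
$$
k+2\zeta,\ \ k+\zeta,\ \ k,\ k+s_1,\ k,\ \dots,\ k+s_r,\ k,\qquad\zeta=\pm1,\quad1\le r\le n,\quad s_r=-\zeta. \tag{3.2}
$$

**Lemma 3.4 (Opposite edges).** *For every $n\ge1$ we have $\langle Y_n\rangle\le Cn^2D$.*

*Proof.* Fix $r$, and consider a tuple $\sigma$ with a marked subpath (3.2). Move the last letter to the first place by $r-1$ adjacent transpositions, obtaining $\sigma=\sigma^1,\dots,\sigma^r$. Then
$$
f(\sigma)\le2f(\sigma^r)+2r\sum_{j<r}\Big(\sqrt{f(\sigma^j)}-\sqrt{f(\sigma^{j+1})}\Big)^2 .
$$
We sum this over all marked tuples.

The map $\sigma\mapsto\sigma^r$ is injective on marked tuples. In $\sigma^r$ the marked subpath starts with $k+2\zeta,k+\zeta,k,k-\zeta$, which are four sides of a cell. So if $\sigma^r\in\Omega_t$, it admits a flip (b) there, and the first terms sum to at most $2D$.

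A pair $(\sigma^j,\sigma^{j+1})$ of distinct tuples determines the place of the swap and the value of $k$. It therefore determines the first marked edge, which is the nearest preceding edge whose direction has the parity of $k$ but is not $k$. Given $r$, it then determines $j$ and $\sigma$. So the second terms sum to at most $2rD$. Summing over $r\le n$ gives the claim. $\square$

At a junction of type $0$, let $\rho_i$ be the proportion of letters $+1$ among $s^i_1,\dots,s^i_\ell$, and set $\Delta:=\max_{i,j}|\rho_i-\rho_j|$. For the other types we set $\Delta:=0$ and $I_i:=0$.

**Lemma 3.5 (Herring's condition).** *At every junction, $\langle\Delta\rangle\le C(\ell^{-1/2}+\ell D^{1/4})$.*

*Proof.* All functions below vanish unless the type is $0$. Put $w_i:=\rho_i(1-\rho_{i+1})$, so that $\widetilde I_i=w_i$, and let $F:=w_0-w_1$.

By (2.2), a junction move maps $\{I_0=1\}$ bijectively onto $\{I_1=1\}$ and changes each $\rho_i$ by at most $1/\ell$. Hence
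$$
|\langle FI_0\rangle-\langle FI_1\rangle|\le C(\ell^{-1}+\sqrt D).
$$
Since $F$ is invariant under permutations of the letters, Lemma 3.3 gives
$$
\langle F^2\rangle=\langle Fw_0\rangle-\langle Fw_1\rangle\le C(\ell^{-1}+\ell^2\sqrt D).
$$
The same bound holds for the other differences $w_i-w_j$.

It remains to show that $\Delta\le C\max|w_i-w_j|$. The $w_i$ are the probabilities of three disjoint events for independent letters. So, after relabelling cyclically, $w_0\le1/3$. With $x=\rho_0-\rho_1$ and $y=\rho_1-\rho_2$ we have
$$
w_0-w_2=x+(1-\rho_0)y,\qquad w_1-w_0=-(1-\rho_1)x+\rho_1y .
$$
This linear system in $(x,y)$ has determinant $1-w_0\ge2/3$, and the claim follows. $\square$

### 3.2. The error functional

**Lemma 3.6 (Potentials).** *There are $\psi_1,\dots,\psi_q\in C^{1,1}(\mathbb T\times[0,T])$ such that $g_i:=\psi_{R_i}-\psi_{L_i}$ satisfies $g_i=0$ and $\nabla g_i=\nu$ on $\Gamma_i(t)$, for all $i$ and $t$.*

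*Proof.* Let $d_i$ be the signed distance from a short $C^2$ prolongation of $\Gamma_i(t)$, positive on the left. It is $C^2$ in $(x,t)$ near the arc. Along $\Gamma_i$, away from the junctions, take $\psi_{R_i}=-\psi_{L_i}=d_i/2$.

Near a junction $J(t)$, the function $d_0+d_1+d_2$ vanishes at $(J(t),t)$ together with its space-time gradient. Indeed, the three normals sum to zero, and hence so do the normal velocities (compare the relation between heights in [2]). Also $\sum_jd_j^2$ is comparable to $|x-J(t)|^2$. Therefore the functions
$$
\widehat g_i:=d_i-(d_0+d_1+d_2)\,\frac{d_i^2}{d_0^2+d_1^2+d_2^2}
$$
are $C^{1,1}$ and sum to zero. Moreover $\widehat g_i=0$ and $\nabla\widehat g_i=\nu$ on $\Gamma_i$. Take $\psi_{R_i}=(\widehat g_i-\widehat g_{i-1})/3$, so that $\psi_{R_i}-\psi_{L_i}=\widehat g_i$.

The required conditions are preserved when these local choices are joined by a partition of unity. $\square$

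Note that $g_0+g_1+g_2=0$ for the three arcs at a junction.

**Lemma 3.7 (Stream function).** *For each $t$ there is a function $U$ on the $r_0$-neighbourhood of $\Gamma(t)$, with values in $\mathbb R/\frac A2\mathbb Z$ and $C^{1,1}$ norm bounded uniformly in $t$, such that*
$$
U=\Theta(\theta_i)\quad\text{and}\quad X:=(\nabla U)^\perp=\partial_tp_i\qquad\text{on }\Gamma_i(t).
$$

*Proof.* By the $120^\circ$ condition, $\Theta(\theta_i)$ modulo $A/2$ is a continuous function on $\Gamma(t)$. The field $G:=-(\partial_tp_i)^\perp$ is Lipschitz on $\Gamma(t)$, and its tangential component is $V=\partial_s\Theta(\theta_i)$. Two nearby points $x,y\in\Gamma(t)$ are joined in $\Gamma(t)$ by a path of length at most $C|x-y|$. So the increment of $\Theta$ from $x$ to $y$ is $G(x)\cdot(y-x)+O(|x-y|^2)$.

By Whitney's theorem [23, Chapter VI], a function and a Lipschitz field related in this way on a closed set extend to a $C^{1,1}$ function and its gradient, with controlled norm. We apply the theorem to the two components of $e(4\pi\Theta/A)$, and take $\frac A{4\pi}$ times the argument of the extension. $\square$

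We now define
$$
\mathcal E(\sigma,t):=\int_{\mathbb T}\big(\psi_{\sigma(x)}(x,t)-\psi_{u_t(x)}(x,t)\big)\,dx .
$$
Let $\sigma\in\mathcal A_t(2\delta)$ and $\sigma(x)\ne u_t(x)$. Both colours occur in $u_t$ within $O(\delta)$ of $x$, so $x$ is within $O(\delta)$ of an arc $\Gamma_i$ with these two colours. By Lemma 3.6, and since the grains have angles $120^\circ<180^\circ$,
$$
c\operatorname{dist}(x,\Gamma_i)\le\psi_{\sigma(x)}(x,t)-\psi_{u_t(x)}(x,t)\le C\operatorname{dist}(x,\Gamma_i). \tag{3.3}
$$
In particular $\mathcal E\ge0$, and $\mathcal E\le C\eta^2$ on $\mathcal A_t(\eta)$.

**Lemma 3.8 (Coercivity).** *For $\sigma\in\mathcal A_t(2\delta)$ and every $i$,*
$$
\int_{\gamma_i}\operatorname{dist}(x,\Gamma_i)^2\,ds\le C(\mathcal E+\varepsilon),\qquad\max_{x\in\gamma_i}\operatorname{dist}(x,\Gamma_i)\le C(\mathcal E+\varepsilon)^{1/3}.
$$

*Proof.* Take two consecutive edges of $\gamma_i$ at distance $r\ge C\varepsilon$ from $\Gamma_i$. For one of the colours $\mu\in\{R_i,L_i\}$, they are at distance at least $cr$ from $\{u_t=\mu\}$.

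View them as edges of the boundary of $\{\sigma=\mu\}$. One of them has one of the two middle directions among the four in Lemma 2.6, so the opposite direction does not occur nearby. The row of cells which starts from this edge, perpendicularly to it and on the side of $\mu$, therefore keeps the colour $\mu$ for a distance $r_0/20$. By (3.3), the initial portion of this row of length $cr$ contributes at least $cr^2\varepsilon$ to $\mathcal E$.

Each cell lies in at most six such rows, which proves the first inequality. For the second, note that if a point of $\gamma_i$ is at distance $r$ from $\Gamma_i$, then a portion of $\gamma_i$ of length $r/2$ is at distance at least $r/2$. $\square$

### 3.3. The drift of the error functional

Cut each $\gamma_i$, from its first vertex, into *blocks* of $2\ell+2$ edges and a shorter remainder. To a string of length $\ell$, with mean letter $m$, associate the number
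$$
\Big|\frac1\ell\sum_{j<\ell}s_js_{j+1}-m^2\Big| .
$$
Let $Z(\sigma)$ be $\ell\varepsilon$ times the sum of these numbers over the strings starting at the first or second edge of a block.

For a junction $J$ of type $0$, with three-colour vertex $v$, set
$$
B_J:=\frac A3\sum_iI_i\,(g_i-g_{i+1})(v,t)-\frac A4\sum_is_1^i\,g_i(v,t).
$$
For the other types set $B_J:=0$.

We call $\sigma$ *clean* if none of its flips decreases $H$ and $Y_{\ell+1}(\sigma)=0$. In a clean configuration each block uses at most three directions. Indeed, otherwise the closest two opposite edges in the block would give, by (D1) and (D2), a subpath (3.2).

**Proposition 3.9 (Drift inequality).** *If $\sigma\in\mathcal A_t(2\delta)$, then $(\partial_t+\mathcal L)\mathcal E\le C$. If moreover $\sigma$ is clean, then*
$$
(\partial_t+\mathcal L)\mathcal E\le C\mathcal E+\sum_JB_J+C(Z+\ell^{-1}).
$$

*Proof.* *Step 1: summation by parts.* Fix $i$ and write $g=g_i$. Let $\gamma_i$ have vertices $z_0,\dots,z_n$, and let its $j$-th edge have midpoint $x_j$ and direction $\varphi_j$. Put
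$$
\vartheta_j:=\frac{\varphi_j+\varphi_{j+1}}2,\qquad b_j:=\vartheta_j-\vartheta_{j-1}\in\{0,\pm1\}.
$$
We have $b_j\neq0$ exactly when the edges $j-1,j,j+1$ are sides of one cell. This cell lies on the left if $b_j=1$ and on the right if $b_j=-1$, and its centre is $y_j=x_j+\frac{\sqrt3}2\varepsilon b_je_{\varphi_j}^\perp$. Its flip changes $\mathcal E$ by $A\varepsilon^2(b_jg(y_j)+O(\varepsilon^2))$.

A flip (a) has rate $1/2$ and corresponds to one index $j$. A flip (b) has rate $1$ and corresponds to two indices. So the flips (a) and (b) on $\gamma_i$ contribute $\frac A2\sum_{j=2}^{n-1}b_jg(y_j)+O(\varepsilon)$ to $\mathcal L\mathcal E$, with a correction $O(1)$ only when a flip (d) is available. Expanding $g$ and summing by parts, this contribution is
$$
\frac A2\big[\vartheta_{n-1}g(z_n)-\vartheta_1g(z_0)\big]+\frac A2\sum_j\Big[-\vartheta_j\big(g(x_{j+1})-g(x_j)\big)+\frac{\sqrt3}2\varepsilon\,b_j^2\,\nabla g(x_j)\cdot e_{\varphi_j}^\perp\Big]+O(\varepsilon). \tag{3.4}
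$$
This is bounded, and so are $\partial_t\mathcal E$ and the contributions of the flips (c) and (d). The first assertion follows. From now on $\sigma$ is clean.

*Step 2: averaging on blocks.* A block $P$, with endpoints $z_P,z_P'$, consists of a string of length $\ell$ and one more edge. Let $k$ and $m$ be the parameter and the mean letter of the string. Let $(\xi_1,\xi_2)$ be the components of $\nabla g(z_P)$ in the frame $(e_k,e_k^\perp)$. Freezing $\nabla g$ on $P$ costs $O(\ell^2\varepsilon^2)=O(\varepsilon)$.

Consider a letter $s$ followed by a letter $s'$. At both ends of its edge $\vartheta=k+s/2$, and the midpoints of the two neighbouring edges differ by $\varepsilon(\frac32,\frac{\sqrt3}2s)$. We have $b=0$ on its edge and $b^2=(1-ss')/2$ on the next one. So this letter contributes to the sum in (3.4) the quantity
$$
-k\varepsilon\Big(\tfrac32\xi_1+\tfrac{\sqrt3}2s\,\xi_2\Big)-\frac\varepsilon2\Big(\tfrac32s\,\xi_1+\tfrac{\sqrt3}2ss'\,\xi_2\Big).
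$$
Summing over the letters and replacing $ss'$ by $m^2$, we obtain
$$
-\Big(k+\frac m2\Big)\,\ell\varepsilon\Big(\tfrac32\xi_1+\tfrac{\sqrt3}2m\,\xi_2\Big)=-\Big(k+\frac m2\Big)\big(g(z_P')-g(z_P)\big)+O(\varepsilon).
$$
The angle $\alpha_P\in S_k$ of the chord $z_P'-z_P$ satisfies $\tan(\alpha_P-\frac{k\pi}3)=m/\sqrt3+O(1/\ell)$. That is, $\Theta(\alpha_P)=\frac A2(k+\frac m2)+O(1/\ell)$. There are at most $C/(\ell\varepsilon)$ blocks, so the second term of (3.4) equals
$$
-\sum_P\Theta(\alpha_P)\big(g(z_P')-g(z_P)\big)+O(Z+\ell^{-1}).
$$

Let $U_i$ be the real lift of $U$ near $\Gamma_i$ which equals $\Theta(\theta_i)$ on $\Gamma_i$. Add and subtract $\int_{\gamma_i}U_i\,dg$, and integrate by parts. Then (3.4) becomes
$$
\Big[\big(\tfrac A2\vartheta-U_i\big)g_i\Big]_{z_0}^{z_n}+\int_{\gamma_i}g_i\,dU-\sum_P\big(\Theta(\alpha_P)-U_i(z_P)\big)\big(g_i(z_P')-g_i(z_P)\big)+O(Z+\ell^{-1}), \tag{3.5}
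$$
where $\vartheta$ stands for $\vartheta_1$ at $z_0$ and for $\vartheta_{n-1}$ at $z_n$. We treat the three terms in turn.

*Step 3: the junctions.* The boundary term in (3.5) is unchanged if the arc is reversed, so we may use the convention of Section 2.3. Near the junction, the functions $U_i-Ai$ are lifts of $U$ which agree at $J(t)$, and hence coincide. Since $\sum_ig_i=0$, the boundary terms at the three-colour vertex $v$ sum to
$$
-\frac A2\sum_i(\vartheta^i_1-2i)\,g_i(v),
$$
where $\vartheta_1^i$ is the value of $\vartheta_1$ on $\gamma_i$.

For type $\iota=\pm1$ we have $\vartheta_1^i-2i=\iota/2$ for every $i$, so the sum vanishes. No junction cell can flip in this case, since $\sigma$ is clean. For type $0$ we have $\vartheta_1^i-2i=s_1^i/2$. Adding the contribution of the flips (c), we obtain $B_J+O(\varepsilon)$.

*Step 4: transport.* The field $X$ is divergence free, and its flux through an oriented curve, from right to left, is $\int dU$. Apply the divergence theorem to $\psi_\mu X$, integrated against $\mathbf 1_{\{\sigma=\mu\}}-\mathbf 1_{\{u_t=\mu\}}$, and sum over $\mu$. The integrals over $\Gamma_i$ vanish because $g_i=0$ there. For the same reason, the motion of $\Gamma(t)$ produces no boundary term in $\partial_t\mathcal E$. Thus
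$$
\partial_t\mathcal E+\sum_i\int_{\gamma_i}g_i\,dU=\sum_\mu\int\big(\mathbf 1_{\{\sigma=\mu\}}-\mathbf 1_{\{u_t=\mu\}}\big)(\partial_t+X\cdot\nabla)\psi_\mu\,dx .
$$
The function $(\partial_t+X\cdot\nabla)g_i$ is Lipschitz in $x$. It vanishes on $\Gamma_i$, since $g_i(p_i(\cdot,t),t)=0$ and $X=\partial_tp_i$. By (3.3), the right-hand side is therefore at most $C\mathcal E$.

*Step 5: the dissipative term.* Let $r_P:=\operatorname{dist}(z_P,\Gamma_i)$, and let $\theta_P$ be the tangent angle at the point of $\Gamma_i$ nearest to $z_P$. Then $U_i(z_P)=\Theta(\theta_P)+O(r_P)$ and
$$
g_i(z'_P)-g_i(z_P)=|z'_P-z_P|\,\big(\sin(\alpha_P-\theta_P)+O(r_P+\ell\varepsilon)\big).
$$
By (2.1), $|\alpha_P-\theta_P|\le\pi/2$. Hence
$$
\big(\Theta(\alpha_P)-\Theta(\theta_P)\big)\sin(\alpha_P-\theta_P)\ge c\,(\alpha_P-\theta_P)^2 .
$$
By Young's inequality and Lemma 3.8, the third term of (3.5) is at most
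$$
C\sum_P\ell\varepsilon\,(r_P+\ell\varepsilon)^2\le C(\mathcal E+\ell\varepsilon).
$$
Since $\ell\varepsilon\le\ell^{-1}$, Steps 3–5 give the second assertion. $\square$

## 4. Proof of Theorem 3.1

*Step 1: the error is small in mean.* We average the terms in Proposition 3.9. By Lemma 3.4,
$$
\langle\mathbf 1_{\text{not clean}}\rangle\le C\ell^2D .
$$
Under a uniformly random permutation of $\ell$ given letters, the variable $\frac1\ell\sum s_js_{j+1}$ has mean $m^2+O(1/\ell)$ and variance $O(1/\ell)$. So Lemma 3.3 gives
$$
\langle Z\rangle\le C(\ell^{-1/2}+\ell^2\sqrt D).
$$
Permutations of letters do not move the three-colour vertex. Hence $\widetilde B_J$ is obtained from $B_J$ by replacing $I_i$ with $\rho_i(1-\rho_{i+1})$ and $s^i_1$ with $2\rho_i-1$. Since $\sum_ig_i=0$, it vanishes when the $\rho_i$ are equal, and so $|\widetilde B_J|\le C\Delta$. Lemmas 3.3 and 3.5 give
$$
|\langle B_J\rangle|\le C(\ell^{-1/2}+\ell D^{1/4}+\ell^2\sqrt D).
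$$
By Lemma 3.2 and Hölder's inequality, the time integrals of all these bounds are at most $C\varepsilon^{1/13}$.

Let $\mathcal E_t:=\mathcal E(\sigma_{t\wedge\tau},t\wedge\tau)$. It is nonnegative by (3.1), and $\mathcal E_0\le C\varepsilon^{1/10}$. Dynkin's formula and Proposition 3.9 yield
$$
\mathbb E\mathcal E_t\le C\varepsilon^{1/13}+C\int_0^t\mathbb E\mathcal E_s\,ds .
$$
By Gronwall's lemma, $\mathbb E\mathcal E_t\le C\varepsilon^{1/13}$ on $[0,T]$.

*Step 2: the error is small uniformly in time.* The process $\mathcal E_t$ has drift at most $C$. Its jumps have size at most $C\varepsilon^2$ and total rate at most $C\varepsilon^{-3}$. So its martingale part $M_t$ satisfies $\mathbb E\sup_tM_t^2\le C\varepsilon$.

Let $h:=\varepsilon^{1/39}$. Outside an event of probability at most $Ch$, we have $\sup_t|M_t|\le h$, and $\mathcal E_t\le h$ at all multiples of $h$ in $[0,T]$. Then $\sup_t\mathcal E_t\le Ch$. By Lemma 3.8, with probability at least $1-Ch$,
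$$
\max_i\max_{x\in\gamma_i}\operatorname{dist}(x,\Gamma_i(t))\le\eta:=C\varepsilon^{1/117}\qquad\text{for all }t\le\tau\wedge T. \tag{4.1}
$$

On this event the three-colour vertices are within $C\eta$ of the junctions, so the Hausdorff distance between $\gamma_i$ and $\Gamma_i(t)$ is at most $C\eta$. Moreover, $\sigma_t$ is constant on each component of the complement of the $\eta$-neighbourhood of $\Gamma(t)$. By (3.1) it equals $u_t$ there. It remains to bound the probability that (4.1) holds and $\tau\le T$, and we assume both in Steps 3 and 4.

*Step 3: a misaligned edge persists.* Define the *excess* of an edge of $\gamma_i$ as its angle with the tangent at the point of $\Gamma_i(t)$ nearest to its midpoint, minus $\pi/2$. Up to time $\tau$ all excesses are at most $O(\delta)$, and by (D2) they are negative near the junctions. By (3.1) and (4.1), at time $\tau$ some edge has excess greater than $\delta/2$.

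We follow this edge backwards in time while its excess exceeds $\delta/4$. It is then away from the junctions. So, by Lemma 2.7, it keeps its direction, and its midpoint $x(t)$ moves by jumps of size $\sqrt3\varepsilon$ along a fixed line perpendicular to it. The excess is continuous between jumps and changes by $O(\varepsilon)$ at a jump. At time $0$ all excesses are less than $\delta/4$. Hence there is $t'<\tau$ such that the excess is $\delta/4+O(\varepsilon)$ at $t'$ and is greater than $\delta/4$ on $(t',\tau]$.

The derivative of the signed distance $d_i$ along the fixed line has modulus $\sin(\text{excess})$. In a space-time neighbourhood of $(x(t'),t')$ of fixed size, this modulus is at least $\delta/8$ and the excess is less than $\delta/2$. While the edge stays in this neighbourhood, (4.1) gives
$$
\tfrac\delta8\,|x(t)-x(t')|\le2\eta+C(t-t').
$$
Since the jumps are small, the edge stays there for a time $c>0$. Therefore $\tau-t'\ge c$.

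*Step 4: a misaligned edge forces many opposite edges.* Let $n:=\lceil K\eta/\varepsilon\rceil$, with $K$ a large constant. We claim that
$$
Y_n(\sigma_t)\ge cn\qquad\text{for }t\in(t',\tau). \tag{4.2}
$$
By symmetry, we may suppose that the edge of Step 3 has direction $k+2$, and that the tangent angle is $\frac{k\pi}3+\frac\pi6$ minus the excess. Consider the $2n$ edges which follow it, grouped in consecutive pairs. They lie in a ball of radius $O(\eta)$, and their directions belong to $\{k-1,\dots,k+2\}$. Let $w$ be their sum.

Each pair advances by at least $\frac{\sqrt3}2\varepsilon$ along $e(\frac{k\pi}3+\frac\pi6)$, whose left normal is $e_{k+2}$. In this ball the tangent of $\Gamma_i$ is rotated clockwise from that vector by at least $\delta/5$. Both ends of the subpath are within $\eta$ of $\Gamma_i$. Hence, for large $K$,
$$
w\cdot e_{k+2}\le-cn\varepsilon+C\eta\le-c'n\varepsilon .
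$$
A pair has a nonnegative component along $e_{k+2}$ unless it contains an edge of direction $k-1$, in which case the component is at least $-\frac32\varepsilon$. So at least $cn$ of these edges have direction $k-1$. Each of them is the last letter of a subpath (3.2), which starts at the nearest preceding edge of direction $k+2$. This proves (4.2).

*Step 5: conclusion.* By Steps 3 and 4 and Lemmas 3.4 and 3.2,
$$
\mathbb P\big(\text{(4.1) holds and }\tau\le T\big)\le\frac Cn\int_0^T\langle Y_n\rangle_t\,dt\le Cn\varepsilon|\log\varepsilon|\le C\varepsilon^{1/117}|\log\varepsilon| .
$$
Together with Step 2, this proves the theorem for small $\varepsilon$. $\square$

### 4.1. The von Neumann–Mullins law

*Proof of Theorem 1.2.* Orient the boundary of the grain $G(t)$ counterclockwise. Over one turn the tangent angle increases by $2\pi$, so $\Theta$ increases by $3A$. Each of the $n$ corners accounts for an angle $\pi/3$, that is, for an increment $A/2$ of $\Theta$. Hence
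$$
\frac d{dt}|G(t)|=-\int_{\partial G(t)}\partial_s\Theta(\theta)\,ds=\frac A2\,(n-6).
$$
By Theorem 3.1, $A\varepsilon^2\mathcal N(t)=|G(t)|+O(\varepsilon^{1/120})$ uniformly in $t$, and the assertion follows. $\square$

## 5. Examples

Assumption (N) is an open condition, so it holds for a positive time if it holds initially. In the first example it holds for the whole life of the flow.

**Example 5.1 (Deformed honeycombs).** Let $\{\Gamma(t)\}_{t\in[0,T]}$ be a regular flow such that no tangent of $\Gamma(0)$ is singular. This is the case for every $C^1$-small deformation of a regular honeycomb with sides parallel to the $e_k$. We claim that (N) holds on $[0,T]$.

As long as no tangent is singular, the deviation $\chi$ of $\theta$ from the nearest multiple of $\pi/3$ is a continuous function on $\Gamma(t)$. Let $\chi_0:=\max_{\Gamma(0)}|\chi|<\pi/6$, and let $F\ge0$ be a convex $C^2$ function vanishing exactly on $[-\chi_0,\chi_0]$. If $\lambda$ is the tangential velocity, then $\partial_t\theta=\partial_sV+\lambda\kappa$ and $\partial_t(ds)=(\partial_s\lambda-V\kappa)\,ds$. At a junction the three values of $V$ sum to zero, and so do those of $\lambda$. Hence the boundary terms cancel, and
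$$
\frac d{dt}\int_{\Gamma(t)}F(\chi)\,ds=-\int_{\Gamma(t)}\big(F''(\chi)+F(\chi)\big)\,a(\theta)\kappa^2\,ds\le0 .
$$
Thus $|\chi|\le\chi_0$ at all times, and Theorem 1.1 applies on the whole of $[0,T]$.

In the second example the arcs do have singular tangents, and a grain shrinks to a point.

**Example 5.2 (A homothetically shrinking grain).** We construct a curved triangle with vertices on the half-lines spanned by $e_1,e_3,e_5$. Put $\widehat a(\alpha):=a(\alpha+\frac\pi2)$, which is an even function. A convex arc with support function $h(\alpha)$, dilated by the factor $\sqrt{2(T_*-t)}$, solves (1.1) exactly when
$$
h''+h=\widehat a/h .
$$
Solve this equation with $h(0)=h_0>0$ and $h'(0)=0$. Since $h\ge h_0\cos\alpha$, the solution exists on $[-\frac\pi6,\frac\pi6]$. The endpoint with normal angle $\pi/6$ lies on the half-line spanned by $e_1$ exactly when the quantity
$$
h'\big(\tfrac\pi6\big)\cos\tfrac\pi6-h\big(\tfrac\pi6\big)\sin\tfrac\pi6=-h_0\sin\tfrac\pi3+\int_0^{\pi/6}\cos\big(\tfrac\pi3-\alpha\big)\,\frac{\widehat a}{h}\,d\alpha
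$$
vanishes. The integral $I:=\int_0^{\pi/6}\widehat a/h$ satisfies $I\le C/h_0$. Since $h\le h_0+I$, it also satisfies $I\ge c/(h_0+I)$. So the quantity above is negative for large $h_0$ and positive for small $h_0$, and it vanishes for some $h_0$.

The resulting arc and its rotations by $\pm120^\circ$ bound a triangle. At each vertex two sides meet the outer half-line at $120^\circ$, and all three tangents are parallel to sides of the cells.

Now take $q\ge4$ and a three-coloured honeycomb of side $1/3$ in $\mathbb T$. At a junction with directions $e_1,e_3,e_5$, insert this triangle with a fourth colour, taking $T_*$ small. Letting the triangle shrink homothetically, we obtain a regular flow satisfying (N) on $[0,T]$ for every $T<T_*$. By Theorems 1.1 and 1.2, the lattice grain shrinks self-similarly in the limit, and loses $3/2$ cells per unit of unscaled time.
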